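\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exa}[thm]{Example}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}\def\W{\mathbb W}
\def\EE{\mathscr E}\def\PP{\mathscr P}\def\QQ{\mathscr Q}\def\GG{\mathscr G}\def\AA{\mathscr A}
\def\NN{\mathbf N}\def\d{\mathrm d}\def\e{\mathrm e}\def\vv{\varepsilon}\def\HS{\mathrm{HS}}
\def\Var{\operatorname{Var}}\def\cost{\operatorname{cost}}\def\dist{\operatorname{dist}}
\allowdisplaybreaks

\title{\bf Exact Wasserstein Asymptotics for Empirical Measures on Noncompact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu_t$ be the empirical measure of the (reflecting) diffusion generated by $L=\Delta+\nabla V$ on a complete $d$-dimensional manifold, with invariant probability measure $\mu=\e^V\d x$. We prove that $t\E^\mu[\W_2(\mu_t,\mu)^2]$ always converges to $\sum_i2\lambda_i^{-2}\in(0,\infty]$, where $\lambda_i$ are the non-trivial eigenvalues of $-L$ and the sum is read as $\infty$ if the spectrum is not discrete. No assumption on curvature, convexity or the heat kernel is needed. This confirms a conjecture of F.-Y. Wang. For $d\ge5$ we find the limit of $t^{2/(d-2)}\W_2(\mu_t,\mu)^2$ on a class of weighted manifolds that includes all compact ones. For $V=-\kappa|x|^\alpha$ on $\R^d$ and its Lipschitz perturbations, we obtain the exact first order asymptotics for all $d\ge1$ and $\alpha>1$.
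\end{abstract}

\section{Introduction}

Throughout, $M$ is a connected complete Riemannian manifold of dimension $d$, whose smooth boundary $\partial M$ may be empty. We write $\rho$ for its length distance and put $\rho_o=\rho(o,\cdot)$ for a fixed $o\in M$. The function $V\in C^1(M)$ is normalized so that $\mu(\d x)=\e^{V(x)}\d x$ belongs to the set $\PP$ of probability measures on $M$. Let $X_t$ be the diffusion generated by $L=\Delta+\nabla V$ and reflected at $\partial M$. Its semigroup is $P_t$, its heat kernel with respect to $\mu$ is $p_t$, and $\P^\nu,\E^\nu$ refer to the initial distribution $\nu$. We study the quadratic Wasserstein distance $\W_2(\mu_t,\mu)$, where
$$\mu_t:=\frac1t\int_0^t\delta_{X_s}\d s,\qquad t>0.$$
If $-L$ has discrete spectrum $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$, put
$$\Sigma:=\sum_{i=1}^\infty\frac2{\lambda_i^2},$$
and otherwise put $\Sigma:=\infty$.

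On compact manifolds, Wang and Zhu \cite{WZ} proved that $t\E[\W_2(\mu_t,\mu)^2]\to\Sigma$ when $\partial M$ is empty or convex. There $\Sigma<\infty$ exactly when $d\le3$. The order of $\E[\W_2(\mu_t,\mu)^2]$ is $t^{-1}\log t$ for $d=4$, with a known constant on closed manifolds \cite{TWZ}, and $t^{-2/(d-2)}$ for $d\ge5$. The survey \cite{Wsur} gives the limit for non-convex boundaries only up to a constant factor, and leaves open the existence of a limit for $d\ge5$.

The noncompact case was taken up by Wang \cite{W22}. He bounded the upper limit of $t\E[\W_2(\mu_t,\mu)^2]$ by $4\Sigma$ when $P_t$ has finite trace. He bounded the lower limit by $\Sigma$ under ultracontractivity, a lower curvature bound and convexity of $\partial M$. In \cite[Remark 1.1]{W22} he conjectured that the limit is $\Sigma$, singling out the one-dimensional Ornstein--Uhlenbeck process. Upper bounds for wider classes of processes have since been obtained in \cite{W24,SWWZ,PP}. To our knowledge the conjecture has remained open, as has the true order of convergence for the multidimensional Ornstein--Uhlenbeck process.

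\subsection{The renormalization limit}

We will refer to the Poincar\'e inequality
\begin{equation}\label{PI}
\mu(f^2)-\mu(f)^2\le\lambda_1^{-1}\mu(|\nabla f|^2),\qquad f\in C_b^1(M),
\end{equation}
for some $\lambda_1>0$. It holds whenever $\Sigma<\infty$. Let $\PP_k:=\{\nu\in\PP:\nu\le k\mu\}$ and
$$\PP_*:=\Big\{\nu\in\PP:\ \int_0^\infty\d s\int_M\rho_o^2\,\d|\nu P_s-\mu|<\infty\Big\}.$$
Under \eqref{PI}, $\PP_*$ contains every $\nu$ with compact support or with a density in $L^2(\mu)$. In the ultracontractive case it also contains every $\nu$ allowed in \cite[Theorem 1.1(1)]{W22}. See Lemma \ref{L3}.

\begin{thm}\label{T1}
\begin{enumerate}
\item[$(1)$] If $\Sigma=\infty$, then $t\W_2(\mu_t,\mu)^2\to\infty$ in $\P^\nu$-probability for every $\nu\in\PP$.
\item[$(2)$] If $\Sigma<\infty$, then for every $\nu\in\PP$,
$$t\W_2(\mu_t,\mu)^2\to\sum_{i=1}^\infty\frac{2\xi_i^2}{\lambda_i^2}\quad\text{in law under }\P^\nu,$$
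where the $\xi_i$ are independent standard normal variables. Moreover,
\begin{equation}\label{LIM}
\lim_{t\to\infty}t\,\E^\nu[\W_2(\mu_t,\mu)^2]=\Sigma
\end{equation}
for every $\nu\in\PP_*$, and uniformly in $\nu\in\PP_k$ for each $k\ge1$.
\end{enumerate}
\end{thm}

\paragraph{Remark 1.1.} In particular, \eqref{LIM} holds for $\nu=\mu$ with no hypothesis at all, and the rate is $t^{-1}$ if and only if $\Sigma<\infty$. Compact manifolds with non-convex boundary are included. The proof does not regularize by the heat semigroup, so the short time kernel estimate named as the obstacle in \cite{W22} plays no role.

\subsection{Dimension at least five}

For $d\ge5$ put $\beta:=\frac2{d-2}\in(0,1)$. The upper bound will use the following condition.
\begin{enumerate}
\item[(H)] The inequality \eqref{PI} holds, and there are a constant $C_0$ and at most countably many disjoint open sets $B_i\subset M\setminus\partial M$, covering $M$ up to a null set, with the following properties. Each $B_i$ is a $C_0$-bi-Lipschitz image of an open Euclidean cube of side at most $1$, the oscillation of $V$ on $B_i$ is at most $C_0$, and
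$$\sum_iw_i^{1-\beta}<\infty,\qquad w_i:=\int_{B_i}(1+\rho_o^2)\,\d\mu.$$
\end{enumerate}
A smooth triangulation shows that (H) holds on every compact $M$. On $\R^d$ it holds as soon as \eqref{PI} holds and $\log(1+|\nabla V(x)|)=o(|x|)$ at infinity. Indeed, $\mu$ then has exponential tails \cite{AMS}, and a unit cube at distance $r$ from the origin can be cut into $\e^{o(r)}$ cubes on which $V$ oscillates by at most $1$.

\begin{thm}\label{T2}
Let $d\ge5$ and $I:=\int_M\e^{(1-\beta)V(x)}\d x\in(0,\infty]$. There is a constant $c_d\in(0,\infty)$, depending only on $d$, such that the following assertions hold.
\begin{enumerate}
\item[$(1)$] In general, $\liminf_{t\to\infty}t^\beta\E^\mu[\W_2(\mu_t,\mu)^2]\ge c_dI$.
\item[$(2)$] Under {\rm(H)} we have $I<\infty$ and
$$\lim_{t\to\infty}t^\beta\W_2(\mu_t,\mu)^2=c_dI,$$
in $\P^\nu$-probability for every $\nu\in\PP$, and in $L^1(\P^\nu)$ for every $\nu\in\PP_*$.
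\end{enumerate}
\end{thm}

\paragraph{Remark 1.2.} Up to the normalization of Brownian motion, $c_d$ is the interlacement constant of Mariani and Trevisan \cite{MT}. They proved the upper bound on the flat torus, conjectured the corresponding bound on weighted manifolds, and asked in particular about the Ornstein--Uhlenbeck process. Theorem \ref{T2} settles this for the quadratic cost, with equality. Huesmann, Goldman and Trevisan \cite{HGT} showed that the subadditive and superadditive constants of quadratic matching coincide, by a method that also applies to Brownian occupation measures; see also \cite{HW}. We therefore claim no novelty for the flat torus or for Lemma \ref{L6} below. We include a short proof of that lemma in the dual form that we need.

\subsection{Example}

For $d\le3$ let $a_d:=(2\pi)^{-d}\int_{\R^d}(1+|\xi|^2)^{-2}\d\xi$, so that $a_1=\frac14$, $a_2=\frac1{4\pi}$ and $a_3=\frac1{8\pi}$. We write $f\sim g$ when $f/g\to1$.

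\begin{exa}\label{EX}
Let $M=\R^d$ and $V=-U+W$. Here $U$ is positively homogeneous of degree $\alpha>1$, and is positive and $C^2$ away from the origin, while $W\in C^1(\R^d)$ has bounded gradient. Put $\gamma:=d\alpha-4(\alpha-1)$. Then \eqref{PI} holds, and for every $\nu\in\PP_*$ we have the following.
\begin{enumerate}
\item[$(1)$] If $\gamma<0$, then $\Sigma<\infty$ and $t\E^\nu[\W_2(\mu_t,\mu)^2]\to\Sigma$.
\item[$(2)$] If $\gamma\ge0$ and $d\le4$, then $t\E^\nu[\W_2(\mu_t,\mu)^2]\sim\Theta_t$, where
$$\Theta_t:=\begin{cases}\displaystyle2a_d\int_{\{1\le U\le\log t\}}\big(\tfrac12|\nabla U|\big)^{d-4}\d x,&d\le3,\\[3mm]
\displaystyle\frac1{8\pi^2}\int_{\R^4}(\log t-U)^+\d x,&d=4.\end{cases}$$
\item[$(3)$] If $d\ge5$, then {\rm(H)} holds and $t^\beta\E^\nu[\W_2(\mu_t,\mu)^2]\to c_dI$.
\end{enumerate}
\end{exa}

For $U=\kappa|x|^\alpha$, the case considered in \cite{W22},
$$\Theta_t\sim\begin{cases}
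\alpha^{-1}(\kappa\alpha/2)^{d-4}\log\log t,&\gamma=0,\\
\gamma^{-1}(\kappa\alpha/2)^{d-4}(\kappa^{-1}\log t)^{\gamma/\alpha},&\gamma>0,\ d\le3,\\
\frac{\alpha}{16(\alpha+4)}\kappa^{-4/\alpha}(\log t)^{1+4/\alpha},&d=4.\end{cases}$$
The upper bounds on $\E[\W_2(\mu_t,\mu)^2]$ in \cite{W22} are of order $t^{-1}\log t$ for $\gamma=0$ and $t^{-2(\alpha-1)/((d-2)\alpha+2)}$ for $\gamma>0$. For the Ornstein--Uhlenbeck operator $L=\Delta-x\cdot\nabla$ and any starting point $x$, we get
$$\E^x[\W_2(\mu_t,\mu)^2]\sim\begin{cases}
\frac{\pi^2}3\,t^{-1},&d=1,\\
2\,t^{-1}\log\log t,&d=2,\\
2\,t^{-1}\log t,&d=3,\\
\frac1{12}\,t^{-1}(\log t)^3,&d=4,\\
c_d(2\pi)^{\frac d{d-2}}\big(\frac{d-2}{d-4}\big)^{\frac d2}\,t^{-\frac2{d-2}},&d\ge5.\end{cases}$$

\paragraph{Remark 1.3.} The logarithms arise because only the region $\{\e^V\ge1/t\}$ contributes. The same mechanism is known for independent Gaussian samples \cite{Le,CP}. We do not compute $c_d$, and we do not claim that (H) is necessary. When $d\le4$ and $\Sigma=\infty$, we determine the exact rate only for the potentials of Example \ref{EX}.

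\section{Proof of Theorem \ref{T1}}

Write $A=-L$ and $\EE(f)=\mu(|\nabla f|^2)$. Let $G$ be the inverse of $A$ on the orthogonal complement of the constants in $L^2(\mu)$, with $G1=0$. Then $\Sigma=2\|G\|_\HS^2$. Compact supports are allowed to meet $\partial M$. For a finite signed measure $\sigma$ of total mass zero, let
$$\|\sigma\|_{-1}:=\sup\{\sigma(\phi):\ \phi\text{ bounded and Lipschitz},\ \EE(\phi)\le1\}.$$
For $g\in L^2(\mu)$, let $\|g\|_{-1}:=\|(g-\mu(g))\mu\|_{-1}=\|G^{1/2}g\|_{L^2(\mu)}$. If $m_g$ is the spectral measure of $A$ at $g-\mu(g)$, the Markov property gives
\begin{equation}\label{VAR}
t\,\E^\mu|\mu_t(g)-\mu(g)|^2=\int\frac2\lambda\Big(1-\frac{1-\e^{-\lambda t}}{\lambda t}\Big)m_g(\d\lambda)\ \uparrow\ 2\|g\|_{-1}^2\quad\text{as }t\uparrow\infty.
\end{equation}

The first lemma is a variant of the estimates in \cite{AST,Le,Pe} and \cite[Theorem A.1]{W22}. We need it for singular measures.

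\begin{lem}\label{L1}
Let $\nu_0,\nu_1\in\PP$ satisfy $\nu_0\ge a\mu$ and $\nu_1\ge b\mu$, where $a,b\ge0$ and $a+b>0$. Then
$$\W_2(\nu_0,\nu_1)\le\frac2{\sqrt a+\sqrt b}\,\|\nu_1-\nu_0\|_{-1}.$$
The same holds on a Euclidean cube with its uniform distribution.
\end{lem}

\begin{proof}
For bounded Lipschitz $\phi$, let $\phi_0=\phi$ and $\phi_s=\inf_y\{\phi(y)+\rho(y,\cdot)^2/(2s)\}$. This function is Lipschitz in $(s,x)$ and non-increasing in $s$, and $\partial_s\phi_s\le-\frac12|\nabla\phi_s|^2$ almost everywhere \cite[Section 3]{AGS}. Put
$$r_s=(1-s)\sqrt a+s\sqrt b,\qquad\theta_s=\frac2{\sqrt a+\sqrt b}\int_0^sr_u\,\d u.$$
Then $\theta_1=1$ and $\nu_s:=(1-\theta_s)\nu_0+\theta_s\nu_1\ge r_s^2\mu$. Hence, for almost every $s$,
$$\frac{\d}{\d s}\nu_s(\phi_s)\le\theta_s'\|\nu_1-\nu_0\|_{-1}\EE(\phi_s)^{1/2}-\frac{r_s^2}2\EE(\phi_s)\le\frac{2\|\nu_1-\nu_0\|_{-1}^2}{(\sqrt a+\sqrt b)^2}.$$
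Integrate over $[0,1]$ and use the Kantorovich formula $\frac12\W_2(\nu_0,\nu_1)^2=\sup_\phi\{\nu_1(\phi_1)-\nu_0(\phi)\}$.
\end{proof}

Since $M$ is complete, every bounded Lipschitz function of mean zero can be approximated by mean zero functions in $C_c^\infty(M)$, both in energy and boundedly pointwise. By separability, the approximants can be taken from a fixed countable set. Orthonormalizing this set with respect to $\EE$, we get mean zero functions $e_j\in C_c^\infty(M)$ such that
$$\|\sigma\|_{-1}^2=\sum_j\sigma(e_j)^2$$
for every $\sigma$ as above. We identify $\sigma$ with the sequence $(\sigma(e_j))_j$. The local Poincar\'e inequality gives $\|e_j\|_{-1}<\infty$. The functions $u_j=A^{1/2}e_j$ form an orthonormal basis of the mean zero subspace of $L^2(\mu)$, and $\|e_j\|_{-1}=\|Gu_j\|_{L^2(\mu)}$. As $G$ is closed, it follows that
\begin{equation}\label{SIG}
\Sigma=2\sum_j\|e_j\|_{-1}^2,
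\end{equation}
whether or not the two sides are finite.

It is classical that $\|\cdot\|_{-1}$ linearizes $\W_2$ along bounded perturbations of $\mu$; see \cite[Section 7.6]{Vi}. The next lemma removes the boundedness.

\begin{lem}\label{L2}
\begin{enumerate}
\item[$(1)$] For each $m$ there is a constant $C_m$ such that
$$\Big(\sum_{j\le m}\nu(e_j)^2\Big)^{1/2}\le\W_2(\nu,\mu)+C_m\W_2(\nu,\mu)^2,\qquad\nu\in\PP.$$
\item[$(2)$] Assume \eqref{PI}. If $t_n\to\infty$, $\nu_n\in\PP$ and $\sqrt{t_n}(\nu_n-\mu)\to z$ in $\ell^2$, then $\sqrt{t_n}\,\W_2(\nu_n,\mu)\to|z|$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\phi$ be in the span of $e_1,\dots,e_m$, with $\EE(\phi)=1$. Then $|\nabla\phi|$ is Lipschitz with a constant $C_m$ independent of $\phi$, so
$$|\phi(y)-\phi(x)|\le\rho(x,y)|\nabla\phi|(x)+C_m\rho(x,y)^2.$$
Integrate against an optimal coupling of $\mu$ and $\nu$, and maximize over $\phi$.

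(2) The measures $g\mu$, with $g$ bounded and of mean zero, are dense in $\ell^2$. Indeed, if $(b_j)$ is orthogonal to all of them, then $\sum b_je_j$ converges in $L^2(\mu)$ by \eqref{PI} and must vanish, so $b=0$. For such a $g$ put $\nu_n'=(1+t_n^{-1/2}g)\mu$. Since $\nu_n'\ge(1-o(1))\mu$, Lemma \ref{L1} gives
$$\W_2(\nu_n,\mu)\le\W_2(\nu_n,\nu_n')+\W_2(\nu_n',\mu)\le(1+o(1))\big(2\|\nu_n-\nu_n'\|_{-1}+t_n^{-1/2}\|g\|_{-1}\big).$$
Thus $\limsup\sqrt{t_n}\,\W_2(\nu_n,\mu)\le2|z-g\mu|+|g\mu|$. Letting $g\mu\to z$ proves the upper bound. The lower bound follows from (1) on letting $m\to\infty$.
\end{proof}

To change the initial distribution we use maximal coupling \cite{SS}. For any $\nu\in\PP$ there are processes $X,Y$ with laws $\P^\nu,\P^\mu$ and a random time $\tau$ such that $X_s=Y_s$ for $s\ge\tau$, and
$$\P(\tau>s)=\tfrac12|\nu P_s-\mu|(M),\qquad s>0.$$
Since $\nu P_1\ll\mu$ and $P_s$ is ergodic, $\tau<\infty$ almost surely. Let $\mu_t^X,\mu_t^Y$ be the two empirical measures.

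\begin{lem}\label{L3}
The variable $Z:=\int_0^\infty\rho(X_s,Y_s)^2\d s$ is almost surely finite, and
\begin{equation}\label{CPL}
t\,\W_2(\mu_t^X,\mu_t^Y)^2\le Z.
\end{equation}
If $\nu\in\PP_*$, then $\E Z<\infty$. Under \eqref{PI}, we have $\nu\in\PP_*$ in each of the following cases: $\nu$ has a density in $L^2(\mu)$; $\nu$ has compact support; $p_1$ is bounded and $\int_0^1\nu P_s(\rho_o^2)\d s<\infty$.
\end{lem}

\begin{proof}
Finiteness follows from $\tau<\infty$, and \eqref{CPL} from the coupling $t^{-1}\int_0^t\delta_{(X_s,Y_s)}\d s$. By maximality, on $\{X_s\ne Y_s\}$ the laws of $X_s$ and $Y_s$ are the positive and negative parts of $\nu P_s-\mu$. So $\E\rho(X_s,Y_s)^2\le2\int\rho_o^2\,\d|\nu P_s-\mu|$.

Under \eqref{PI}, $\rho_o$ has an exponential moment \cite{AMS}. For $\nu=h\mu$ we have
$$\int\rho_o^2\,\d|\nu P_s-\mu|\le\|\rho_o^2\|_{L^2(\mu)}\|h\|_{L^2(\mu)}\e^{-\lambda_1s}.$$
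It therefore suffices that $\nu P_1$ have a density in $L^2(\mu)$ and that $\int_0^1\nu P_s(\rho_o^2)\d s<\infty$. This covers the third case. For the second, note that $\|p_1(x,\cdot)\|_{L^2(\mu)}^2=p_2(x,x)$ is locally bounded. So is $u=\int_0^\infty\e^{-s}P_s\rho_o^2\,\d s$, by local elliptic estimates, since it is a lower semicontinuous weak solution of $(1-L)u=\rho_o^2$ with the Neumann condition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\Xi_t=(\sqrt t\,\mu_t(e_j))_j$. By the Kipnis--Varadhan theorem \cite{KV}, under $\P^\mu$ the variable $\sqrt t\,\mu_t(g)$ converges in law to $N(0,2\|g\|_{-1}^2)$ whenever $\mu(g)=0$ and $\|g\|_{-1}<\infty$. Hence the finite-dimensional marginals of $\Xi_t$ converge to those of a centered Gaussian sequence $\Xi$ with covariance $2\mu(Gu_i\,Gu_j)$. The $e_j$ are bounded, so the coupling shows that the same is true under every $\P^\nu$.

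(1) By Lemma \ref{L2}(1), for all $r>0$ and $m\ge1$,
\begin{align*}
\limsup_{t\to\infty}\P^\nu\big(t\W_2(\mu_t,\mu)^2\le r\big)&\le\P\Big(\sum_{j\le m}\Xi_j^2\le2r\Big)\le\e^{2r}\E\,\e^{-\sum_{j\le m}\Xi_j^2}\\
&\le\e^{2r}\Big(1+4\sum_{j\le m}\|e_j\|_{-1}^2\Big)^{-1/2}.
\end{align*}
By \eqref{SIG}, this tends to zero as $m\to\infty$.

(2) We first work under $\P^\mu$. By \eqref{VAR} and \eqref{SIG}, $\sup_t\E^\mu\sum_{j>m}\Xi_{t,j}^2\to0$ as $m\to\infty$. So $\Xi_t\to\Xi$ in law in $\ell^2$, and $\E^\mu|\Xi_t|^2\to\Sigma=\E|\Xi|^2$. In particular, $|\Xi_t|^2$ is uniformly integrable as $t\to\infty$. The covariance operator of $\Xi$ has eigenvalues $2\lambda_i^{-2}$, so $|\Xi|^2$ has the law stated in the theorem.

Lemma \ref{L2}(2) and tightness give $t\W_2(\mu_t,\mu)^2-|\Xi_t|^2\to0$ in probability. Since $t\W_2(\mu_t,\mu)^2\le4|\Xi_t|^2$ by Lemma \ref{L1},
\begin{equation}\label{L1C}
\E^\mu\big|t\W_2(\mu_t,\mu)^2-|\Xi_t|^2\big|\to0.
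\end{equation}
This proves (2) for $\nu=\mu$.

For general $\nu$, use the coupling and put, for $\vv\in(0,1)$,
$$\mu_t'=\frac1t\Big(\int_0^\vv\delta_{Y_s}\d s+\int_\vv^t\delta_{X_s}\d s\Big).$$
For each integer $n\ge1$, the measures $\int_\vv^n(\delta_{X_s}-\mu)\d s$ and $\int_\vv^n(\delta_{Y_s}-\mu)\d s$ almost surely belong to $\ell^2$, because $\nu P_\vv\ll\mu$. Taking $n\ge\tau$, we see that $\sqrt t\,\|\mu_t'-\mu_t^Y\|_{-1}\to0$ almost surely. As before, it follows that $\sqrt t\,\W_2(\mu_t',\mu)\to|\Xi|$ in law. Moreover,
$$t\,\W_2(\mu_t',\mu_t^X)^2\le\int_0^\vv\rho(X_s,Y_s)^2\d s,$$
and the right side tends to zero with $\vv$. This proves convergence in law under $\P^\nu$. For $\nu\in\PP_*$, the bound $t\W_2(\mu_t^X,\mu)^2\le2Z+2t\W_2(\mu_t^Y,\mu)^2$ gives uniform integrability, and hence \eqref{LIM}.

Finally let $\nu=h\mu\in\PP_k$. By \eqref{VAR}, shifting the path by a fixed time $T$ changes $\Xi_t$ by at most $2\sqrt{T\Sigma/t}$ in $L^2(\P^\mu;\ell^2)$. Together with \eqref{L1C}, this gives
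$$t\E^\nu[\W_2(\mu_t,\mu)^2]=\E^\mu\big[P_Th(X_0)|\Xi_t|^2\big]+o(1)$$
uniformly on $\PP_k$. Now $|P_Th-1|\le k$ and $\|P_Th-1\|_{L^2(\mu)}\le k\e^{-\lambda_1T}$. Letting $t\to\infty$ and then $T\to\infty$, and using the uniform integrability of $|\Xi_t|^2$, we obtain the uniform convergence.
\end{proof}

\section{Proof of Theorem \ref{T2}}

From now on the diffusion is stationary unless stated otherwise, and $C$ denotes a constant that may change from line to line.

We begin with an estimate that holds in every dimension under \eqref{PI}. Let $\QQ$ be a finite partition of $M$, up to null sets, into cells of positive measure. Let $\Pi_\QQ$ be the conditional expectation with respect to $\QQ$ in $L^2(\mu)$, and put
$$\mu_t^\QQ=\sum_{Q\in\QQ}\frac{\mu_t(Q)}{\mu(Q)}1_Q\mu,\qquad\cost(Q)=\W_2(1_Q\mu_t,1_Q\mu_t^\QQ)^2.$$
Here $\W_2$ is extended in the usual way to measures of equal mass. For an orthogonal projection $\Pi$, let
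$$\NN(\Pi)=\|\Pi G\Pi\|_\HS=\|G^{1/2}\Pi G^{1/2}\|_\HS.$$
The Hilbert--Schmidt norm is monotone on non-negative operators. So $\NN(\Pi)$ increases when $\Pi$ or $G$ is increased. It is also subadditive in $\Pi$, and is at most $\lambda_1^{-1}$ if $\Pi$ has rank one. We will also use the min-max principle: if $S\ge0$ is compact, the $j$-th largest eigenvalue of $\Pi S\Pi$ is at most that of $S$.

\begin{lem}\label{L4}
We have $\W_2(\mu_t,\mu_t^\QQ)^2\le\sum_Q\cost(Q)$ and
\begin{equation}\label{COST}
\E\cost(Q)\le\min\{\mu(Q)\operatorname{diam}(Q)^2,\ 4\mu(1_Q\rho_o^2)\}.
\end{equation}
If $\QQ$ refines $\QQ'$, then
\begin{equation}\label{PRO}
t\,\E\|\mu_t^\QQ-\mu_t^{\QQ'}\|_{-1}^2\le2\NN(\Pi_\QQ-\Pi_{\QQ'})^2.
\end{equation}
In particular, $t\,\E[\W_2(\mu_t^\QQ,\mu)^2]\le8\NN(\Pi_\QQ)^2$.
\end{lem}

\begin{proof}
The first two assertions follow by transporting within each cell, using the product coupling and $\E\mu_t=\mu$ for \eqref{COST}. Let $\Pi=\Pi_\QQ-\Pi_{\QQ'}$. Choose an orthonormal basis $(g_j)$ of its range such that $\Pi Gg_j=s_jg_j$. The density of $\mu_t^\QQ-\mu_t^{\QQ'}$ is $\sum\mu_t(g_j)g_j$, so its squared norm is $\sum s_j\mu_t(g_j)^2$. By \eqref{VAR}, $t\E\mu_t(g_j)^2\le2s_j$, which proves \eqref{PRO}. For the last assertion take $\QQ'=\{M\}$ and apply Lemma \ref{L1}.
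\end{proof}

For the rest of this section let $d\ge5$. Let $O$ be an open set with compact closure in $M\setminus\partial M$. Choose $r_0>0$ such that $\exp_x$ is $2$-bi-Lipschitz on $B(0,2r_0)\subset T_xM\cong\R^d$ for all $x\in O$. A \emph{chart at time $t$} is a map
$$\Phi(z)=\exp_x(v+\ell z),\qquad|z|<r_0/\ell,\qquad\ell=(t\e^{V(x)})^{-1/(d-2)},$$
with base point $x\in O$ and offset $|v|<r_0$. Put $\omega_\Phi(\cdot)=t\ell^{-2}\mu_t(\Phi(\cdot))$. As $t\to\infty$ and $v\to0$, the pulled back metric divided by $\ell^2$ tends to the Euclidean metric, and the density of $\E\omega_\Phi$ tends to $1$. Both limits are locally uniform.

\begin{lem}\label{L5}
Let $t\to\infty$ along a sequence, and let $\Phi_t$ be charts whose offsets tend to zero. Then $\omega_{\Phi_t}$ converges in law, for the vague topology, to a random measure $\omega$ such that, for $0\le f\in C_c(\R^d)$,
$$\E\,\e^{-\omega(f)}=\e^{-\Lambda(f)},\qquad\Lambda(f):=\inf_{w\in C_c^\infty(\R^d)}\int\big(|\nabla w|^2+f(1-w)^2\big)\d z.$$
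Two such sequences whose base points stay a positive distance apart converge jointly to independent copies of $\omega$. For bounded $f$ with compact support,
\begin{equation}\label{MOM}
\E\omega(f)=\int f\,\d z,\qquad\Var\omega(f)=2\int f(-\Delta)^{-1}f\,\d z.
\end{equation}
\end{lem}

The measure $\omega$ is the occupation measure of Brownian interlacements \cite{Sz}, but we use only the properties stated here.

\begin{proof}
Let $F=\ell^{-2}f\circ\Phi_t^{-1}$ and $q_t(u)=t\EE(u)+t\mu(Fu^2)$. By the Feynman--Kac formula, $\E\,\e^{-\omega_{\Phi_t}(f)}=\int\e^{-\lambda}m_t(\d\lambda)$, where $m_t$ is the spectral measure of $t(A+F)$ at the function $1$. We show that $m_t\to\delta_{\Lambda(f)}$. It suffices to prove that, for $s>0$,
\begin{equation}\label{RES}
\int\frac{m_t(\d\lambda)}{s+\lambda}=\sup_u\{2\mu(u)-s\mu(u^2)-q_t(u)\}\to\frac1{s+\Lambda(f)}.
\end{equation}
Since $t\ell^{d-2}\e^{V(x)}=1$, the form $q_t$ converges in the chart to $\int(|\nabla u|^2+fu^2)\d z$. The test functions $u=c(1-w\circ\Phi_t^{-1})$, with $c\in\R$ and $w\in C_c^\infty$, give the lower bound in \eqref{RES}.

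For the upper bound, consider the maximizer $u_t=(s+t(A+F))^{-1}1$. It satisfies $0\le u_t\le1/s$ and $q_t(u_t)\le1/s$. Hence $\EE(u_t)\to0$. By the local Poincar\'e inequality and boundedness, $u_t$ converges along a subsequence to a constant $c$ in $L^2(\mu)$. Let $c_t$ be the mean of $u_t\circ\Phi_t$ over the domain of the chart, so that $c_t\to c$. The function $w_t=c_t-u_t\circ\Phi_t$ has bounded Dirichlet integral on this ball. By the scale invariant Sobolev--Poincar\'e inequality, it is bounded in $L^{2d/(d-2)}$.

Any weak $H^1_{\rm loc}$ limit $w$ of $w_t$ therefore has $\nabla w\in L^2(\R^d)$ and $w\in L^{2d/(d-2)}(\R^d)$. Such a $w$ can be approximated in these norms by functions in $C_c^\infty$. Consequently, along the subsequence,
$$\liminf q_t(u_t)\ge\int\big(|\nabla w|^2+f(c-w)^2\big)\d z\ge c^2\Lambda(f).$$
Since $2c-c^2(s+\Lambda(f))\le(s+\Lambda(f))^{-1}$, this proves \eqref{RES}.

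The measures $\omega_{\Phi_t}$ are tight because their means are locally bounded, so they converge in law. For two charts, decrease $r_0$ so that their images are disjoint. The same argument then gives the exponent $\Lambda(f_1)+\Lambda(f_2)$.

Finally, substituting $sw$ for $w$ gives, as $s\downarrow0$,
\begin{align*}
\Lambda(sf)&=s\int f-s^2\sup_w\int\big(2fw-|\nabla w|^2-sfw^2\big)\\
&=s\int f-s^2\int f(-\Delta)^{-1}f+o(s^2).
\end{align*}
This proves \eqref{MOM} for $0\le f\in C_c(\R^d)$. The general case follows by polarization and a monotone class argument.
\end{proof}

Let $Q_K=(0,K)^d$ and $\bar\omega=K^{-d}\omega(Q_K)$. Let $\AA_K$ be the set of pairs $\phi,\psi\in C_c(Q_K)$ such that $\psi(y)-\phi(x)\le|x-y|^2$ for all $x,y\in\R^d$. Define
$$S_K=K^{-d}\W_2(1_{Q_K}\omega,\bar\omega1_{Q_K}\d x)^2,\qquad D_K=K^{-d}\sup_{(\phi,\psi)\in\AA_K}\Big\{\omega(\psi)-\int\phi\,\d x\Big\}\ge0.$$

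\begin{lem}\label{L6}
We have $\sup_{K\ge1}\E S_K<\infty$, and $\E(S_K-D_K)^+\to0$ as $K\to\infty$.
\end{lem}

\begin{proof}
(a) \emph{A priori bounds.} Write $Q=Q_K$ and $S=S_K$. For $1\le k\le K$, cut $Q$ into $n$ equal cubes of side between $k/2$ and $k$. Let $\omega^k$ be the function equal on each of them to the average density of $\omega$. Let $\|\cdot\|_{-1,Q}$ be the norm dual to $(\int_Q|\nabla\phi|^2\d x)^{1/2}$, and put
$$H=K^{-d}\|\omega^k-\bar\omega\|_{-1,Q}^2,\qquad J=K^{-d}\int_Q(\omega^k)^2\d x.$$
Let $\eta_j$ be the Neumann eigenvalues of the unit cube, so that $\eta_j\ge j^{2/d}/C$. By \eqref{MOM}, $\Var\omega(g)\le2\|g\|_{-1,Q}^2$ if $g$ is supported in $Q$ and has integral zero. The proof of \eqref{PRO} and the min-max principle therefore give
\begin{equation}\label{HK}
\E H\le2K^{4-d}\sum_{1\le j<n}\eta_j^{-2}\le Ck^{4-d}.
\end{equation}
By \eqref{MOM} we also have $\E J\le C$ and $\E(\bar\omega-1)^2\le CK^{2-d}$.

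Let $\Omega=\{\frac12\le\bar\omega\le2\}$. On $\Omega$, Lemma \ref{L1} gives $S\le4dk^2+16H$. Off $\Omega$ we have $S\le dK^2\bar\omega\le2dK^2(\bar\omega-1)^2$. So for every event $\Gamma$,
$$\E[S1_\Gamma]\le4dk^2\P(\Gamma)+Ck^{4-d}.$$
Thus $\E S_K$ is bounded, and it is enough to prove that $(S_K-D_K)^+\to0$ in probability. Since $\P(\Omega)\to1$, we work on $\Omega$.

(b) \emph{The potential is sublinear.} By Brenier's theorem \cite{Vi}, there are Lipschitz functions $\phi,\psi$ on $Q$ with the following properties: $\int_Q\phi=0$; $\psi(y)-\phi(x)\le|x-y|^2$; the map $T=\mathrm{id}+\frac12\nabla\phi$ sends $\bar\omega1_Q\d x$ to $1_Q\omega$; and
$$K^dS=\int_Q\psi\,\d\omega-\bar\omega\int_Q\phi\,\d x=\frac{\bar\omega}4\int_Q|\nabla\phi|^2\d x.$$
In particular, $\int_Q|\nabla\phi|^2\le8K^dS$. We claim that
\begin{equation}\label{SUB}
\delta^2:=K^{-d-2}\int_Q\phi^2\d x\to0\quad\text{in probability}.
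\end{equation}
Let $\zeta_j$, $j\ge1$, be the non-constant orthonormal Neumann eigenfunctions of the unit cube, which are products of cosines. Put $\zeta=1_Q\zeta_j(\cdot/K)$ and $b_j=K^{-d-1}\int\zeta\phi$. Taylor's formula and integration by parts give
$$\omega(\zeta)=\bar\omega\int_Q(\zeta\circ T-\zeta)\,\d x=\frac{\bar\omega}2\eta_jK^{d-1}b_j+O_j(K^{d-2}S).$$
By \eqref{MOM}, $\E\omega(\zeta)^2\le C_jK^{d+2}$. Since $d>4$, it follows that $b_j\to0$ in probability for each $j$. As $\sum_j\eta_jb_j^2\le8S$, we have $\delta^2\le\sum_{j<m}b_j^2+8S/\eta_m$ for every $m$. This proves \eqref{SUB}.

(c) \emph{Truncation.} Fix $k\ge1$ and $\vv\in(0,\frac18)$, and let $K$ be large. Let $[r]$ denote the truncation of $r$ to $[-\vv^2K,\vv^2K]$. Choose a $(\vv K)^{-1}$-Lipschitz function $\chi:\R^d\to[0,1]$ that vanishes where $\dist(\cdot,Q^c)\le\vv K$ and equals $1$ where $\dist(\cdot,Q^c)\ge2\vv K$. Put $\phi_1=\chi[\phi]$ and $\psi_1=\chi[\psi]$. For $x,y\in Q$,
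\begin{equation}\label{CUT}
\big|\psi_1(y)-\phi_1(x)-\chi(y)\big([\psi(y)]-[\phi(x)]\big)\big|\le\vv|x-y|.
\end{equation}
Hence $\psi_1(y)-\phi_1(x)\le(1+\vv)|x-y|^2+\vv$.

Let $\chi_0\in C_c(Q)$ take values in $[0,1]$ and equal $1$ on $Q'=\{\dist(\cdot,Q^c)\ge\vv K/2\}$. If $x$ or $y$ lies outside $Q'$, then either $\psi_1(y)-\phi_1(x)=0$, or $|x-y|\ge\vv K/2$ and $\psi_1(y)-\phi_1(x)\le\vv^2K\le|x-y|^2$. Therefore $(1+\vv)^{-1}(\phi_1,\psi_1-\vv\chi_0)\in\AA_K$, and
\begin{equation}\label{DK}
(1+\vv)K^dD_K\ge\omega(\psi_1)-\int\phi_1\,\d x-2\vv K^d.
\end{equation}

Let $\pi$ be a coupling of $\omega^k\d x$ and $1_Q\omega$ that moves mass only within the small cubes. On its support, $\psi(y)-\phi(x)\le|x-y|^2\le dk^2$. Put
$$E=\{x\in Q:\ |\phi(x)|>\vv^2K/2\ \text{ or }\ \dist(x,Q^c)<3\vv K\}.$$
Then $K^{-d}|E|\le6d\vv+4\vv^{-4}\delta^2$. Consider $\chi(y)([\psi(y)]-[\phi(x)])$ on the support of $\pi$. Where $\psi(y)\le\phi(x)$, it is at least $\psi(y)-\phi(x)$. Elsewhere it is non-negative, and it equals $\psi(y)-\phi(x)$ unless $x\in E$. By \eqref{CUT}, we conclude that $\pi$-almost everywhere
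$$\psi_1(y)-\phi_1(x)\ge\psi(y)-\phi(x)-dk^21_E(x)-\vv\sqrt d\,k.$$
Integrate this against $\pi$. Then replace $\omega^k$ by $\bar\omega$ in the integrals of $\phi$ and $\phi_1$, using the definition of $H$ and $|\nabla\phi_1|\le|\nabla\phi|+\vv$. Finally replace $\bar\omega$ by $1$ in the integral of $\phi_1$, using $|\phi_1|\le K$. With \eqref{DK}, this yields
\begin{align*}
(1+\vv)D_K\ge{}&S-(2\sqrt{8S}+1)\sqrt H-K|\bar\omega-1|\\
&-dk^2\big(6d\vv+4\vv^{-4}\delta^2\big)^{1/2}J^{1/2}-2\vv(1+\sqrt d\,k).
\end{align*}
Let $K\to\infty$, then $\vv\to0$, then $k\to\infty$. By (a) and \eqref{SUB}, we get $(S_K-D_K)^+\to0$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Fix $K$ and $O$. There are finite families $\GG_t$ of charts at time $t$, with offsets tending uniformly to zero, such that the sets $\Phi(Q_K)$, $\Phi\in\GG_t$, are disjoint subsets of $O$ and cover it up to volume $o(1)$. To see this, use Vitali's theorem to cover $O$, up to volume $1/n$, by finitely many disjoint geodesic balls in $O$ of radius at most $1/n$. Fill each ball with a grid of cubes of side $K\ell$ in normal coordinates, and let $n\to\infty$ slowly with $t$. Uniformly in $\Phi\in\GG_t$,
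\begin{equation}\label{WT}
p_\Phi:=t^{\beta-1}\ell^4K^d=(1+o(1))\int_{\Phi(Q_K)}\e^{(1-\beta)V}\d x.
\end{equation}
Lemma \ref{L5} holds along every sequence of charts, so its conclusions are uniform over $\GG_t$.

(a) \emph{Lower bound.} Fix $N>0$ and a finite set $\AA'\subset\AA_K$ containing $(0,0)$. Define a bounded continuous functional on measures by
$$F(\sigma)=N\wedge\max_{(\phi,\psi)\in\AA'}K^{-d}\Big\{\sigma(\psi)-\int\phi\,\d z\Big\}.$$
For each $\Phi\in\GG_t$, choose a maximizing pair for $\sigma=\omega_\Phi$. Transfer it to $\Phi(Q_K)$ and multiply it by $\ell^2$. Summing over $\Phi$ gives functions $\hat\phi,\hat\psi$ on $M$, and
$$\hat\psi(y)-\hat\phi(x)\le(1+o(1))\rho(x,y)^2,\qquad x,y\in M.$$
This is clear if $x$ and $y$ lie in the same cube. Otherwise, $-\hat\phi(x)$ and $\hat\psi(y)$ are at most $1+o(1)$ times the squared distances from $x$ and $y$ to the boundaries of their cubes, and vanish outside the cubes. These distances add up to at most $\rho(x,y)$.

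Integrating against an optimal coupling, we obtain
$$(1+o(1))\,t^\beta\W_2(\mu_t,\mu)^2\ge t^\beta\big(\mu_t(\hat\psi)-\mu(\hat\phi)\big)\ge\sum_{\Phi\in\GG_t}p_\Phi F(\omega_\Phi)-o(1),$$
with deterministic error terms. The last sum converges in $L^2(\P)$ to $\E F(\omega)\int_O\e^{(1-\beta)V}\d x$. Indeed, its mean converges by Lemma \ref{L5} and \eqref{WT}. In its variance, the pairs with base points at distance less than $\vv$ have total weight $O(\vv^d)$, and the other covariances tend uniformly to zero.

Now let $N\uparrow\infty$, let $\AA'$ increase to a dense subset of $\AA_K$, and let $O\uparrow M\setminus\partial M$. With $c_d:=\limsup_{K\to\infty}\E S_K<\infty$, Lemma \ref{L6} gives
\begin{equation}\label{LOW}
\P\big(t^\beta\W_2(\mu_t,\mu)^2\ge r\big)\to1\qquad\text{for every }r<c_dI.
\end{equation}
Once we know that $c_d>0$, this proves (1).

(b) \emph{Upper bound.} Assume (H). By H\"older's inequality, $I\le C\sum w_i^{1-\beta}<\infty$. Fix a finite set $\mathcal J$ of indices, and put $s_{\mathcal J}=\sum_{i\notin\mathcal J}w_i^{1-\beta}$. Given $K$, choose $O$ with compact closure in $B_{\mathcal J}:=\bigcup_{i\in\mathcal J}B_i$ such that $\mu(B_{\mathcal J}\setminus O)\le K^{-3}$. By the $n$-grid of $B_i$ we mean the image of the subdivision of its cube into $n^d$ equal cubes. Its cells have diameter at most $C/n$. Let $\QQ$ consist of the following cells:
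\begin{enumerate}
\item[(i)] the cubes $\Phi(Q_K)$, $\Phi\in\GG_t$, each of which lies in a single $B_i$;
\item[(ii)] for $i\in\mathcal J$, what remains of the cells of the $\lceil t^{1/(d-2)}/K\rceil$-grid of $B_i$;
\item[(iii)] for $i\notin\mathcal J$ with $tw_i\ge1$, the cells of the $\lceil(tw_i)^{1/(d-2)}\rceil$-grid of $B_i$;
\item[(iv)] the union of all the other $B_i$, as one cell.
\end{enumerate}

For a cell of type (i), $t^\beta\cost(\Phi(Q_K))/p_\Phi$ converges in law to $S_K$. This follows from Lemma \ref{L5}, the continuity of $\W_2$ for weak convergence on $\overline{Q_K}$, and $\omega(\partial Q_K)=0$. The ratio is bounded by $C_K\omega_\Phi(Q_K)$, which is uniformly integrable because it converges both in law and in expectation. So the expectation of the ratio tends to $\E S_K$.

By \eqref{COST}, the cells of type (ii) have total expected cost at most $CK^2t^{-\beta}(K^{-3}+o(1))$. Each $B_i$ with $i\notin\mathcal J$ contributes at most $Ct^{-\beta}w_i^{1-\beta}$, whether it falls under (iii) or (iv). Hence
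$$\limsup_{t\to\infty}t^\beta\E[\W_2(\mu_t,\mu_t^\QQ)^2]\le I\,\E S_K+CK^{-1}+Cs_{\mathcal J}.$$

Let $A_i$ be the Neumann operator of $\EE$ on $B_i$. By (H), its $j$-th eigenvalue is at least $j^{2/d}/C$, uniformly in $i$. By \eqref{PI} and Neumann bracketing,
$$G\le C(1+A)^{-1}\le C\bigoplus_i(1+A_i)^{-1}.$$
Suppose $B_i$ contains $n_i$ cells of types (i)--(iii). The min-max principle gives
$$\NN(\Pi_\QQ)^2\le C+C\sum_i\sum_{0\le j<n_i}(1+j)^{-4/d}\le C+C\sum_in_i^{1-4/d}.$$
For $i\in\mathcal J$ and large $t$ we have $n_i\le C_{\mathcal J}K^{-d}t^{d/(d-2)}$. In case (iii), $n_i^{1-4/d}\le C(tw_i)^{1-\beta}$. So Lemma \ref{L4} gives
$$\limsup_{t\to\infty}t^\beta\E[\W_2(\mu_t^\QQ,\mu)^2]\le C_{\mathcal J}K^{4-d}+Cs_{\mathcal J}.$$
Combine the two estimates by the triangle inequality. Let $K\to\infty$ along a sequence realizing $\liminf\E S_K$, and then let $\mathcal J$ exhaust the indices. We obtain
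\begin{equation}\label{UP}
\limsup_{t\to\infty}t^\beta\E[\W_2(\mu_t,\mu)^2]\le I\liminf_{K\to\infty}\E S_K\le c_dI.
\end{equation}

On the flat torus the left side of \eqref{UP} is positive \cite{WZ}, so $c_d>0$. Comparing with \eqref{LOW} also shows that $c_d=\lim\E S_K$. Under (H), \eqref{LOW} and \eqref{UP} together give convergence in $L^1(\P^\mu)$. Since $\beta<1$, the assertions for other initial distributions follow from Lemma \ref{L3}.
\end{proof}

\section{Proof of Example \ref{EX}}

Put $m=\frac12|\nabla U|$. By homogeneity and Euler's identity, $m(x)$ is comparable to $|x|^{\alpha-1}$. Write $V=V_0+W_0$, where $V_0\in C^2(\R^d)$ equals $-U$ for $|x|\ge1$, and $\nabla W_0$ is bounded. For $u\in C_c^1(\R^d)$ and $v=\e^{V/2}u$, we have $\EE(u)=\int|\nabla v-\frac v2\nabla V|^2\d x$. Also,
$$\int\big|\nabla v-\tfrac v2\nabla V_0\big|^2\d x=\int\Big(|\nabla v|^2+\big(\tfrac14|\nabla V_0|^2+\tfrac12\Delta V_0\big)v^2\Big)\d x,$$
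and $\Delta V_0=o(m^2)$ at infinity. So for every $\vv>0$,
\begin{equation}\label{FORM}
\Big|\EE(u)-\int(|\nabla v|^2+m^2v^2)\,\d x\Big|\le\vv\int(|\nabla v|^2+m^2v^2)\,\d x+C_\vv\int v^2\d x.
\end{equation}
Since $m\to\infty$, the spectrum is discrete and \eqref{PI} holds. Assertion (3) now follows from Theorem \ref{T2} and the remark after (H). From now on let $d\le4$.

Let $B$ range over the unit lattice cubes. Let $x_B$ be the center of $B$, and put $m_B=1+m(x_B)$. Let $\hat A$ be the direct sum of the Neumann operators $\hat A_B=-\Delta+m_B^2$ on these cubes, transferred to $L^2(\mu)$ by $v=\e^{V/2}u$. The eigenvalues of $\hat A_B$ are $\eta_j+m_B^2$, $j\ge0$, where the $\eta_j$ enumerate the numbers $\pi^2|k|^2$, $k\in\mathbb N_0^d$. Comparison with integrals gives
\begin{equation}\label{SUM}
\begin{aligned}
\sum_{j\ge0}(\eta_j+m_B^2)^{-2}&\sim a_dm_B^{d-4}&&\text{as }m_B\to\infty,\text{ if }d\le3,\\
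\sum_{j<n}(\eta_j+1)^{-2}&\sim\frac{\log n}{32\pi^2}&&\text{as }n\to\infty,\text{ if }d=4.
\end{aligned}
\end{equation}
We have $m/m_B\to1$ uniformly on $B$ as $|x_B|\to\infty$, so \eqref{FORM} gives $A+C_\vv\ge(1-\vv)\hat A$. Moreover, $G$ is at most $(1+\vv)(A+C_\vv)^{-1}$ plus an operator of finite rank. Hence, for small $\vv$ and every projection of the form $\Pi=\bigoplus_B\Pi_B$,
\begin{equation}\label{BR}
\NN(\Pi)\le(1+3\vv)\Big(\sum_B\|\Pi_B\hat A_B^{-1}\Pi_B\|_\HS^2\Big)^{1/2}+C_\vv.
\end{equation}
If $\gamma<0$, then $d\le3$ and $\sum_Bm_B^{d-4}<\infty$. Taking $\Pi$ to be the identity shows that $\Sigma<\infty$, and (1) follows from Theorem \ref{T1}.

For (2) we need a Bernstein type estimate. Its proof is the usual Feynman--Kac argument, as in \cite{GGW}.

\begin{lem}\label{L7}
For bounded measurable $g$, let $[g]=\min\{\|g\|_\infty,\|g\|_{L^2(\d x)}\}$. For all $p\ge1$ and $t>0$,
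$$\|\mu_t(g)-\mu(g)\|_{L^p(\P)}\le C_p\big(t^{-1/2}\|g\|_{-1}+t^{-1}[g]\big).$$
Moreover, $\|g\|_{-1}\le C\|g\e^{V/2}\|_{H^{-1}(\R^d)}\le C\|g\e^{V/2}\|_{L^{4/3}(\d x)}$.
\end{lem}

\begin{proof}
If $\mu(w)=0$, then \eqref{FORM} and \eqref{PI} give $\|\e^{V/2}w\|_{H^1(\R^d)}^2\le C\EE(w)$. Since $d\le4$, the space $H^1(\R^d)$ embeds in $L^4(\d x)$. This proves the last assertion. It also shows that $\hat g=g-\mu(g)$ satisfies $|\mu(\hat gw^2)|\le C_1[g]\EE(w)$ for some constant $C_1$.

Let $\mu(u^2)=1$ and $w=u-\mu(u)$. If $2C_1|s|[g]\le1$, then
$$s\mu(\hat gu^2)-\EE(u)\le2|s|\,\|g\|_{-1}\EE(u)^{1/2}-\tfrac12\EE(u)\le2s^2\|g\|_{-1}^2.$$
By the Feynman--Kac formula, $\E\exp(st\mu_t(\hat g))\le\exp(2ts^2\|g\|_{-1}^2)$. Taking $s=\pm(\sqrt t\,\|g\|_{-1}+2C_1[g])^{-1}$ completes the proof.
\end{proof}

Let $\gamma\ge0$. Then $\Theta_t\to\infty$, so by Lemma \ref{L3} it suffices to prove (2) for $\nu=\mu$. Fix a small $\vv>0$. Constants denoted by $C$ do not depend on $\vv$, and $t$ is taken large depending on $\vv$. Put
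$$b_B=1-\frac{U(x_B)}{\log t},\qquad R=(\log t)^{1/\alpha}.$$
There are $t^{o(1)}$ cubes with $b_B\ge-1$. Uniformly on these cubes,
\begin{equation}\label{SIZE}
\e^V=t^{b_B-1+o(1)},\qquad|\nabla V|\le Cm_B=t^{o(1)}.
\end{equation}
Call $B$ \emph{inner} if $b_B\ge4\vv$, and \emph{marginal} if $-\vv\le b_B<4\vv$. There are at most $C\vv R^d$ marginal cubes. By homogeneity, $R^\gamma\le C\Theta_t$ for $d\le3$, and $R^4\log t\le C\Theta_t$ for $d=4$. Put
$$\sigma_B=2a_dm_B^{d-4}\quad(d\le3),\qquad\sigma_B=\frac{b_B\log t}{8\pi^2}\quad(d=4).$$
Comparison with the integrals defining $\Theta_t$ gives
\begin{equation}\label{RIE}
(1-C\vv)\Theta_t\le\sum_{B\text{ inner}}\sigma_B\le(1+\vv)\Theta_t.
\end{equation}

\paragraph{Upper bound.} Let $h_B$ and $h_B'$ be the largest powers of $\frac12$ not exceeding $t^{-b_B/2-\vv}$ and $t^{-b_B/2+\vv}$ respectively. The fine partition $\QQ$ cuts each inner or marginal cube into cubes of side $h_B$, and keeps the rest of $\R^d$ as one cell $T$. The coarse partition $\QQ'$ cuts each inner cube into cubes of side $h_B'$, and keeps the rest as one cell $T'$. Then $\QQ$ refines $\QQ'$. By \eqref{COST} and \eqref{SIZE},
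\begin{equation}\label{FINE}
\E[\W_2(\mu_t,\mu_t^\QQ)^2]\le d\sum_{b_B\ge-\vv}\mu(B)h_B^2+4\mu(1_T\rho_o^2)\le t^{-1-\vv+o(1)}.
\end{equation}

Let $Q\subset B$ be a bounded cell of $\QQ'$. Since $d\le4$, Lemma \ref{L7} and \eqref{SIZE} give
$$\Big\|\frac{\mu_t(Q)}{\mu(Q)}-1\Big\|_{L^p(\P)}\le t^{o(1)}\big(t^{-b_B/2}(h_B')^{-d/4}+t^{-b_B}(h_B')^{-d/2}\big)\le t^{-\vv+o(1)}.$$
The final bound also holds for $T'$, because $\mu(T')\ge t^{3\vv-1}$, $\|1_{T'}\|_{-1}^2\le\mu(T')/\lambda_1$ and $[1_{T'}]\le1$. There are at most $t^3$ cells, and $p$ is arbitrary. So the event $\Omega_t=\{\mu_t^{\QQ'}\ge(1-\vv)\mu\}$ fails with probability $O(t^{-N})$ for every $N$. Since $\E[\W_2(\mu_t,\mu)^4]\le C\mu(\rho_o^4)$, the complement of $\Omega_t$ contributes $o(t^{-1})$ to the expected cost.

On $\Omega_t$, Lemma \ref{L1} gives
$$\W_2(\mu_t^\QQ,\mu)\le(1-\vv)^{-1/2}\big(\|\mu_t^{\QQ'}-\mu\|_{-1}+2\|\mu_t^\QQ-\mu_t^{\QQ'}\|_{-1}\big).$$
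With \eqref{PRO} and \eqref{FINE}, this yields
\begin{equation}\label{TWO}
\big(t\E[\W_2(\mu_t,\mu)^2]\big)^{1/2}\le\Big(\frac2{1-\vv}\Big)^{1/2}\big(\NN(\Pi_{\QQ'})+2\NN(\Pi_\QQ-\Pi_{\QQ'})\big)+o(1).
\end{equation}

Let $\Pi_B$ and $\Pi_B'$ be the restrictions of $\Pi_\QQ$ and $\Pi_{\QQ'}$ to $L^2(B,\mu)$. For inner $B$, the rank of $\Pi_B'$ is $(h_B')^{-d}$. When $d=4$, it lies between $t^\vv$ and $t^{2b_B}$. So \eqref{SUM}, \eqref{BR}, \eqref{RIE} and the min-max principle give
\begin{equation}\label{MAIN}
2\NN(\Pi_{\QQ'})^2\le(1+C\vv)\Theta_t.
\end{equation}

Next, with $\Pi_T$ the projection onto the multiples of $1_T$,
$$\Pi_\QQ-\Pi_{\QQ'}\le\bigoplus_{B\text{ inner}}(\Pi_B-\Pi_B')+\bigoplus_{B\text{ marginal}}\Pi_B+\Pi_T.$$
By \eqref{SUM}, a marginal cube contributes to the sum in \eqref{BR} at most $Cm_B^{d-4}$ if $d\le3$, and at most $C\log t$ if $d=4$. The total over marginal cubes is at most $C\vv\Theta_t$.

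Now let $B$ be inner, and let $g$ be in the range of $\Pi_B-\Pi_B'$. Then $g$ has $\mu$-mean zero on each coarse cell in $B$, and $V$ oscillates by at most $1$ on such a cell. By the Poincar\'e inequality on these cells,
$$\mu(gu)^2\le C(h_B')^2\mu(g^2)\mu(1_B|\nabla u|^2)\le C(h_B')^2\mu(g^2)\int_B(|\nabla v|^2+m_B^2v^2)\,\d x.$$
Thus the $j$-th eigenvalue of the compression of $\hat A_B^{-1}$ to this range is at most $C\min\{(h_B')^2,(1+j)^{-2/d}\}$. The rank is at most $h_B^{-d}$, so the sum of the squared eigenvalues is at most
$$C(h_B')^{4-d}+C\sum_{(h_B')^{-d}\le j\le h_B^{-d}}j^{-4/d}\le\begin{cases}Ct^{-\vv},&d\le3,\\C\vv\log t,&d=4.\end{cases}$$
Summing over the inner cubes, we conclude that $\NN(\Pi_\QQ-\Pi_{\QQ'})^2\le C\vv\Theta_t$. By \eqref{TWO} and \eqref{MAIN},
$$t\E[\W_2(\mu_t,\mu)^2]\le(1+C\sqrt\vv)\Theta_t.$$

\paragraph{Lower bound.} Let $\tilde V=V_0+\tilde W$, where $\tilde W$ is a mollification of $W_0$ with $|\tilde W-W_0|\le\vv$. The first and second derivatives of $\tilde W$ are bounded. Fix $\chi\in C_c^\infty((0,1)^d)$ with $0\le\chi\le1$ and $\int\chi^2\ge1-\vv$, and let $\chi_B$ be its translate to $B$. We use only the inner cubes with $|x_B|\ge r_\vv$, where $r_\vv$ is a large constant. For $k\in\Z^d$ with $|k|\le n_B:=t^{b_B/2-\vv}$, put
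$$f_{B,k}=\chi_B\,\e^{-\tilde V/2}\e^{2\pi\mathrm ik\cdot x},\qquad\lambda_{B,k}=4\pi^2|k|^2+m_B^2.$$
The function $\chi_B\e^{(V-\tilde V)/2}$ is at most $\e^{\vv/2}$, and its gradient is bounded by $C_\vv$. So if $r_\vv$ is large enough, \eqref{FORM} and Parseval's identity give
\begin{equation}\label{EN}
\EE\Big(\sum_kz_kf_{B,k}\Big)\le(1+C\vv)\sum_k\lambda_{B,k}|z_k|^2,\qquad z_k\in\mathbb C.
\end{equation}
Since $|\mu(f_{B,k})|^2\le\mu(B)\mu(|f_{B,k}|^2)$, we also have $\Var_\mu(f_{B,k})\ge1-C\vv$. By the Cauchy--Schwarz inequality,
$$\|f_{B,k}\|_{-1}^2\ge\frac{\Var_\mu(f_{B,k})^2}{\EE(f_{B,k})}\ge\frac{1-C\vv}{\lambda_{B,k}}.$$

Define
$$z_{B,k}=(\mu_t-\mu)(\overline{f_{B,k}}),\qquad\phi=\sum_{B,k}\frac{z_{B,k}}{\lambda_{B,k}}f_{B,k},\qquad\Upsilon=\sum_{B,k}\frac{|z_{B,k}|^2}{\lambda_{B,k}}.$$
Then $\phi\in C_c^2(\R^d)$ is real, $(\mu_t-\mu)(\phi)=\Upsilon$, and $\EE(\phi)\le(1+C\vv)\Upsilon$ by \eqref{EN}. By \eqref{PI}, the left side of \eqref{VAR} is at least $2(1-(\lambda_1t)^{-1})\|g\|_{-1}^2$. Hence
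\begin{equation}\label{EY}
t\,\E\Upsilon\ge(1-C\vv)\sum_{B,k}2\lambda_{B,k}^{-2}\ge(1-C\vv)\Theta_t.
\end{equation}
The last step uses \eqref{RIE} and the following estimates. For $d\le3$, the sum of $2\lambda_{B,k}^{-2}$ over $k$ is at least $(1-\vv)\sigma_B$, because $m_B$ is large and $n_B/m_B\to\infty$. For $d=4$, it equals $(4\pi^2)^{-1}\log n_B+O(\log\log t)$, which is at least $\sigma_B-C\vv\log t$.

On the event $\{\|\nabla^2\phi\|_\infty\le\vv\}$, Taylor's formula gives
$$2\phi(y)-2\phi(x)\le|\nabla\phi(x)|^2+(1+\vv)|x-y|^2.$$
Integrating against an optimal coupling of $\mu$ and $\mu_t$, we get on this event
\begin{equation}\label{DUAL}
(1+\vv)\W_2(\mu_t,\mu)^2\ge2\Upsilon-\EE(\phi)\ge(1-C\vv)\Upsilon.
\end{equation}
Also $\Upsilon\le t^4$ always, by \eqref{SIZE}. It therefore remains to show that $\P(\|\nabla^2\phi\|_\infty>\vv)=O(t^{-N})$ for every $N$.

Let $P_B(x)=\sum_kz_{B,k}\lambda_{B,k}^{-1}\e^{2\pi\mathrm ik\cdot x}$, and let $\partial$ denote any derivative of order at most two. On $B$ we have
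$$|\nabla^2\phi|\le t^{(1-b_B)/2+o(1)}\max_\partial\|\partial P_B\|_\infty.$$
For fixed $x$, $\partial P_B(x)=(\mu_t-\mu)(g)$, where $g=\chi_B\e^{-\tilde V/2}q$ and $q$ is a trigonometric polynomial with frequencies $|k|\le n_B$ and coefficients of modulus at most $1$. Since $d\le4$,
$$[g]\le t^{(1-b_B)/2+o(1)}n_B^2,\qquad\|g\e^{V/2}\|_{H^{-1}(\R^d)}\le C_\vv\|q\|_{H^{-1}(\mathbb T^d)}\le C_\vv n_B.$$
So Lemma \ref{L7} gives
$$t^{(1-b_B)/2}\|\partial P_B(x)\|_{L^p(\P)}\le t^{o(1)}\big(t^{-b_B/2}n_B+t^{-b_B}n_B^2\big)\le t^{-\vv+o(1)}.$$
Nikolskii's inequality for trigonometric polynomials gives $\|\partial P_B\|_\infty^p\le C_pn_B^d\int_B|\partial P_B|^p\d x$. Summing over $B$, we obtain $\E\|\nabla^2\phi\|_\infty^p\le t^{2-p\vv+o(1)}$ for every $p\ge1$, which is the required estimate.

By \eqref{EY} and \eqref{DUAL}, $t\E[\W_2(\mu_t,\mu)^2]\ge(1-C\vv)\Theta_t$ for large $t$. Letting $\vv\downarrow0$ in the upper and lower bounds proves (2). \qed

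\end{document}
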